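\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Critical Ising Droplets and Percolation Belong to Different Universality Classes in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The critical droplets of the three-dimensional Ising model are proved to violate an exact exponent relation of percolation. Let $x_1$ be the exponent of an arm confined to a half-space, and $x_2$ that of two arms confined to opposite, disjoint half-spaces. Percolation has $x_2=2x_1$. Ising droplets have $x_2<2x_1$. The underlying estimate is uniform in the scale, so the two models also have different macroscopic crossing probabilities. The proof combines the repulsion of droplets by a wall of opposite spins with reflection positivity and with recent hyperscaling bounds. The existence of exponents or of a scaling limit is not assumed.
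\end{abstract}

\section{Introduction}

Fisher described a critical fluid as a gas of droplets with size distribution $n_A\propto A^{-\tau}$ \cite{Fisher}. In the Ising model, or lattice gas, these droplets are the Fortuin--Kasteleyn clusters \cite{CK,ES}. Percolation clusters follow a law of the same form, and both models are used to interpret nuclear fragmentation.

Barra\~n\'on, L\'opez, Dorso and Castillo \cite{BLDC} asked whether liquid droplets and percolation share a universality class. They fitted $\tau=2.38$ in a simulated spin-1 magnet and compared it with fitted values for the Ising model, for percolation and for heavy ion collisions. From this comparison they argued for a common class. Larger simulations support $\tau\approx2.21$ for Ising droplets \cite{Hou}, close to the value $2.18$ quoted in \cite{BLDC} for percolation. The renormalization group nevertheless predicts two distinct classes.

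To our knowledge this prediction has not been proved in three dimensions. Pei \cite{Pei} and Feng \cite{Feng} obtained polynomial decay of the one-arm probability for Ising droplets and for percolation, respectively. Li, Mei and Xia \cite{LMX} proved hyperscaling relations and multipoint estimates for Ising droplets. Both models are expected to have all of these properties, so they do not separate the classes. Nor is it enough to observe that the Ising bonds are dependent: above six dimensions their one-arm exponent takes the mean-field percolation value $2$ \cite{EGPS}.

In this study we find a relation that separates the two models. Write $|x|$ for the maximum norm on $\Z^3$, $\Lambda_r=\{|x|\le r\}$ and $\partial\Lambda_r=\{|x|=r\}$. For integers $1\le r\le R$, let $A(r,R)$ be the event that an open path joins $\Lambda_r$ to $\partial\Lambda_R$ inside $\Lambda_R\cap\{x\cdot e_1\le-r\}$. Let $A'(r,R)$ be its mirror image in the plane $x\cdot e_1=0$. The two events concern regions at distance $2r$ from each other. Put
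\[
P_1(r,R)=\PP\big(A(r,R)\big),\qquad P_2(r,R)=\PP\big(A(r,R)\cap A'(r,R)\big).
\]
For bond or site percolation at any density, independence gives
\begin{equation}\label{perc}
P_2(r,R)=P_1(r,R)^2 .
\end{equation}
The same holds for every reflection-symmetric model whose range of dependence is less than $2r$.

\begin{theorem}
There are $c,\kappa>0$ such that the droplets of the critical Ising model on $\Z^3$ satisfy, for all $1\le r\le R$,
\begin{equation}\label{main}
P_1(r,R)\ge c\,(r/R)^2,\qquad P_2(r,R)\ge c\,(R/r)^{\kappa}\,P_1(r,R)^2 .
\end{equation}
\end{theorem}

For fixed $r$, define the critical exponents
\[
x_i=\limsup_{R\to\infty}\frac{-\log P_i(r,R)}{\log R},\qquad i=1,2 .
\]

\begin{corollary}
(a) Ising droplets have $x_1\le2$ and $x_2\le2x_1-\kappa$. Hence at least one of their exponents $x_1,x_2$ differs from its percolation value.

(b) There are an integer $K$ and $c'>0$ such that $P_2(r,Kr)-P_1(r,Kr)^2\ge c'$ for every $r$. Hence there is no sequence $r\to\infty$ along which both crossing probabilities have the same limits as in percolation.
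\end{corollary}

Part (a) follows by taking logarithms in \eqref{main}. For part (b), choose $K$ with $cK^\kappa\ge2$.

The closest results of this type are planar. Duminil-Copin and Manolescu measured the influence of boundary conditions in the critical random-cluster model \cite{DM}. Gassmann and Manolescu \cite{GM}, and Radhakrishnan and Tassion \cite{RT}, proved strict inequalities between planar arm exponents. The argument here uses no duality and never glues two paths together.

Section~\ref{known} defines the droplets and lists the results that we use. Section~\ref{wall} shows that a droplet near a wall of opposite spins has an arm exponent greater than $2$. Section~\ref{two} compares this with $x_1\le2$ and proves the theorem. Conclusions are drawn in section~\ref{concl}.

\section{Critical Droplets}\label{known}

Let $\mu$, with expectation $\av{\cdot}$, be the Gibbs measure of the nearest-neighbor Ising model on $\Z^3$ at the critical inverse temperature $\beta_c$. It is unique \cite{ADS}. Give the edges independent Bernoulli variables $\zeta_e$ of parameter $1-e^{-2\beta_c}$. An edge is \emph{open} if $\zeta_e=1$ and its two spins agree. The droplets are the open clusters, and $\PP$ is the law of $(\sigma,\zeta)$. The open edges follow the random-cluster measure with cluster weight $2$. Given the open edges, the droplets have independent symmetric signs \cite{ES,Grimmett}.

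A \emph{plus path} is an open path whose spins are $+1$. The existence of such a path is an increasing event in $(\sigma,\zeta)$. A random variable \emph{lives on} a set if it depends only on the spins in that set and on the $\zeta_e$ with both ends in it. We write $\Lambda_r(x)=x+\Lambda_r$. The constants $c,C>0$ may change from line to line and never depend on the scales.

We use the inequalities of Griffiths and of FKG \cite{FV}, of GHS \cite{GHS} and of Lebowitz \cite{Leb}. We also need two further inequalities.

Ding, Song and Sun \cite[Corollary 1.3]{DSS} have shown that, for a ferromagnet on any finite graph and an external field $h$ of \emph{arbitrary signs},
\begin{equation}\label{dss}
\av{\sigma_u\sigma_v}_h-\av{\sigma_u}_h\av{\sigma_v}_h\le\av{\sigma_u\sigma_v}_0 .
\end{equation}
By a limit, this covers spins fixed to $\pm1$.

Messager and Miracle-Sol\'e \cite{MMS} and Hegerfeldt \cite{Heg} have shown the following. Let $\theta$ be a lattice reflection in a coordinate or diagonal plane, and let the finite set $X$ and the site $v$ lie on the same side of the plane. Then, with $\sigma_X=\prod_{x\in X}\sigma_x$,
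\begin{equation}\label{mms}
\av{\sigma_X\sigma_{\theta v}}\le\av{\sigma_X\sigma_v}.
\end{equation}
Put $G(x)=\av{\sigma_0\sigma_x}$ and $g(r)=G(re_1)$. By \eqref{mms}, $g$ is nonincreasing and $g(3|x|)\le G(x)\le g(|x|)$.

The remaining inputs are specific to three dimensions. Let $\mu_r^+$ be the Ising measure with all spins outside $\Lambda_r$ fixed to $+1$, and let $\pi(r)=\mu^+_r(\sigma_0)$. For every $r\ge1$,
\begin{gather}
\sum_{x\in\Lambda_r}G(x)^2\le Cr^3g(r)^2,\label{bubble}\\
\pi(r)\le C\sqrt{g(r)},\label{hyper}\\
\mu^+_{4r}(E)\le C\mu(E)\quad\text{for every spin event $E$ in $\Lambda_r$.}\label{dens}
\end{gather}
The bubble bound \eqref{bubble} is due to Huang; see (UB) in \cite{LMX}, which also refers to Chang, Liu, Ma and Xu. Li, Mei and Xia deduce \eqref{hyper} from it \cite[Proposition 1.3]{LMX}. The bound \eqref{dens} is then their Proposition 3.1 with $s=L=r$. These three estimates are the only results from recent preprints on which the proof rests.

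Let $\chi_r=\sum_{x\in\Lambda_r}G(x)$. For $1\le r\le R$ we have
\begin{equation}\label{reg}
\chi_r\le Cr^3g(r),\qquad g(r)\le Cg(2r),\qquad g(R)\le C\frac rR\,g(r).
\end{equation}
The first bound is \eqref{bubble} with Cauchy--Schwarz. The second is \eqref{bubble} at radius $2r$, keeping only the terms with $|x|\le r/3$. The third follows from the first, from $\chi_R\ge cR^3g(R)$, and from the sliding-scale infrared bound $\chi_R/R^2\le C\chi_r/r^2$ \cite[Theorem 5.6]{ADC}.

\section{Wall critical exponent $b$}\label{wall}

\subsection{Influence across an annulus}

We first show that a solid block of spins is only weakly coupled to a distant boundary. Two devices are borrowed from \cite[Section 1]{LMX}. One is to hold the spin means fixed while the couplings change. The other is to cancel a bias on a separating layer, which is also attributed there to Chang, Liu, Ma and Xu. We use a linear form of both.

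\begin{lemma}\label{nodal}
Consider a zero-field Ising ferromagnet on a finite graph. Let $Y$ be a real linear combination of spins, and let $f(u)=\av{Y\sigma_u}$. Suppose that $f(a),f(a')>0$ and that every path from $a$ to $a'$ contains a vertex where $f\le0$. Then
\[
f(a)^2+f(a')^2\le\av{Y^2}.
\]
\end{lemma}

\begin{proof}
Apply \eqref{dss} with the field $\varepsilon y$ and expand to second order in $\varepsilon$. For every real vector $y$ and $X=y\cdot\sigma$, this gives
\begin{equation}\label{second}
\operatorname{Cov}(X^2,\sigma_u\sigma_v)\le2\av{X\sigma_u}\av{X\sigma_v}.
\end{equation}
Let $\Gamma_J$ be the positive definite covariance matrix of the spins at couplings $J$. Keep the vector $f$ fixed and set $Q(J)=f\cdot\Gamma_J^{-1}f$. At the original couplings $Q=\av{Y^2}$. Taking $y=\Gamma_J^{-1}f$ in \eqref{second}, we find
\[
\frac{\partial Q}{\partial J_{uv}}=-\operatorname{Cov}(X^2,\sigma_u\sigma_v)\ge-2f(u)f(v).
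\]
So $Q$ does not increase when all couplings with $f(u)f(v)\le0$ are lowered to zero. After this, $a$ and $a'$ lie in different components and their spins are independent. Finally, $Q(J)\ge2z\cdot f-z\cdot\Gamma_Jz$ for every vector $z$. Choose $z$ equal to $f$ at $a,a'$ and zero elsewhere.
\end{proof}

For $R\ge r+2$, contract $\Lambda_r$ to one vertex $a$ and $\{|x|\ge R\}$ to another vertex $a'$. Let $\av{\cdot}'$ be the zero-field expectation on this finite graph, and put $\rho(r,R)=\av{\sigma_a\sigma_{a'}}'$.

\begin{lemma}\label{annulus}
$\rho(r,R)\to0$ as $R/r\to\infty$, uniformly in $r$.
\end{lemma}

\begin{proof}
Let $m(u)\ge0$ be the mean of $\sigma_u$ under $\mu$, given that $\sigma=+1$ on $\Lambda_r$. We first find a layer on which $m$ is small. Fix a large $n$. For $1\le k\le n$ put
\[
t_k=4^{k+1}r,\qquad S_k=\{t_k/2<|x|\le t_k\},\qquad X_k=\frac{1}{|S_k|\sqrt{g(t_k)}}\sum_{x\in S_k}\sigma_x .
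\]
By \eqref{reg}, $\av{X_jX_k}\le C2^{-|j-k|}$. Therefore $\av{|\sum_kX_k|}\le C\sqrt n$.

By FKG and \eqref{dens}, conditioning on the spins outside $\Lambda_{4r}$ multiplies the probability of $\{\sigma=+1\text{ on }\Lambda_r\}$ by at most $C$. By Bayes' rule, conditioning on this event changes the law of those spins by a density at most $C$. The conditional mean of $\sum_kX_k$ is thus at most $C\sqrt n$. For some $k$, with $t=t_k$, we get
\begin{equation}\label{avg}
\frac1{|S_k|}\sum_{v\in S_k}m(v)\le C\sqrt{g(t)/n}.
\end{equation}

This bound also holds pointwise on $\partial\Lambda_t$. By symmetry take $u=(t,u_2,u_3)$ with $0\le u_2,u_3\le t$. For integers $0\le i_1,i_2,i_3\le t/8$, let
\[
v=u-i_1(1,1,0)-i_2(1,0,1)-i_3(1,0,0).
\]
Each of the three moves is a reflection in a plane that has $\Lambda_r$ and the new point on the same side. Expand the indicator $\prod_{x\in\Lambda_r}(1+\sigma_x)/2$ and apply \eqref{mms} to each term. This gives $m(u)\le m(v)$. There are at least $(t/8)^3$ such points $v$, all in $S_k$. Hence \eqref{avg} gives $m(u)\le C\sqrt{g(t)/n}$.

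Now let $m^+(u)$ be the mean of $\sigma_u$ when $\sigma_a=\sigma_{a'}=+1$. By GHS, magnetization is subadditive in nonnegative fields, so $m^+(u)\le m(u)+\pi(R-t-1)$ on $\partial\Lambda_t$. If $R/r$ is large enough in terms of $n$, the last term is at most $\sqrt{g(t)/n}$, by \eqref{hyper} and \eqref{reg}. For $u\in\partial\Lambda_t$ we then have
\begin{equation}\label{layer}
\av{(\sigma_a+\sigma_{a'})\sigma_u}'\le2m^+(u)\le C\sqrt{g(t)/n},\qquad
\av{X_k\sigma_u}'\ge\frac{g(6t)}{\sqrt{g(t)}}\ge c\sqrt{g(t)} .
\end{equation}
The second estimate uses Griffiths' inequality. For $x,y\in S_k$, merging $a$ with $a'$ and using \eqref{dss} gives
\[
\av{\sigma_x\sigma_y}'\le G(x-y)+m^+(x)m^+(y)\le G(x-y)+\pi(t/4)^2 .
\]
Hence $\av{X_k^2}'\le C$.

By \eqref{layer}, we may choose $\lambda\le C/\sqrt n$ so that $Y=\sigma_a+\sigma_{a'}-\lambda X_k$ satisfies $\av{Y\sigma_u}'\le0$ on $\partial\Lambda_t$. The $L^2$ norm $\varepsilon$ of $\lambda X_k$ is at most $C/\sqrt n$. Both $\av{Y\sigma_a}'$ and $\av{Y\sigma_{a'}}'$ are at least $1+\rho-\varepsilon>0$. Lemma~\ref{nodal} now gives
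\[
\sqrt2\,(1+\rho-\varepsilon)\le\sqrt{2(1+\rho)}+\varepsilon .
\]
Since $\sqrt{1+\rho}\le1+\rho/2$, it follows that $\rho\le4\varepsilon\le C/\sqrt n$.
\end{proof}

\subsection{Mixing with pinned spins}

A \emph{pinned measure} is any Gibbs measure at $\beta_c$ in which the spins of some set are fixed to prescribed values, together with the independent variables $\zeta_e$.

\begin{lemma}\label{mix}
For every $\delta>0$ there is an integer $K(\delta)$ with the following property. Let $X\ge0$ live on $\Lambda_r(x)$ and let $X'\ge0$ live on $\{y:|y-x|\ge K(\delta)r\}$. Then, under every pinned measure,
\[
e^{-\delta}\,\E X\,\E X'\le\E[XX']\le e^{\delta}\,\E X\,\E X' .
\]
\end{lemma}

\begin{proof}
The variables $\zeta_e$ can be integrated out. Let $Z(\xi,\xi')$ be the partition function of the annulus $\{r<|y-x|<R\}$, with its pinned spins, given inner spins $\xi$ and outer spins $\xi'$. Put
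\[
\psi(\xi,\xi')=\log\frac{Z(\xi,\xi')\,Z(-,-)}{Z(\xi,-)\,Z(-,\xi')} .
\]
Regard the boundary spins as real variables. The mixed derivatives of $\log Z$ in $\xi$ and $\xi'$ are covariances, and these are nonnegative by FKG. So $\psi$ increases in both arguments, and $0\le\psi\le\psi(+,+)=:4J$. It follows that conditioning on $\xi'$ changes the probability of any $\xi$ by a factor in $[e^{-8J},e^{8J}]$.

Contract the inside and the outside to $a$ and $a'$, keeping the pinned spins of the annulus. With suitable fields at $a$ and $a'$, the law of these two spins is proportional to $e^{J\sigma_a\sigma_{a'}}$. Their covariance is then $\tanh J$. By \eqref{dss}, $\tanh J\le\rho(r,R)$, and Lemma~\ref{annulus} completes the proof.
\end{proof}

Fix a power of two $K_0\ge K(\log2)$ such that $\rho(r,K_0r)\le1/3$ for all $r$.

\subsection{Repulsion by a wall}

Let $\PP^-$ be the limit, as $M\to\infty$, of the measures with all spins of $\{x\cdot e_1\ge0\}\cup\Lambda_M^c$ fixed to $-1$. It is a pinned measure, invariant under translations along the wall $x\cdot e_1=0$. For integers $K\ge1$ define
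\[
w(K)=\sup_{r\ge1}\ \PP^-(\text{a plus path joins }\Lambda_r\text{ to }\partial\Lambda_{Kr}),
\]
and put $w(0)=1$. The function $w$ is nonincreasing. Lemma~\ref{mix} gives $w(K_0KK')\le2w(K)w(K')$. So $j\mapsto\log\big(2w(2^j/K_0)\big)$ is subadditive for $2^j\ge K_0$, and the limit
\[
b=\lim_{K\to\infty}\frac{-\log w(K)}{\log K}\in[0,\infty]
\]
exists.

\begin{lemma}\label{repel}
$b>2$.
\end{lemma}

\begin{proof}
Let $L=nr$ and $K_1=2K_0+3$. Consider the $(2n+1)^2$ points $x\in r\Z^3\cap\Lambda_L$ on the wall. Let $E_x$ be the event that a plus path joins $\Lambda_r(x)$ to $\partial\Lambda_{K_1L}(x)$, and let $X$ count the events $E_x$ that occur. We claim that
\begin{equation}\label{contact}
\PP^-(X>0)\le1/n .
\end{equation}

To prove this, we grow a cube of minus spins in $n$ steps. Put $Q_j=\Lambda_{L+jr}$ for $0\le j\le n$, and $O=\{|x|\ge2K_0L\}$. Let $\phi_j$ be the random-cluster measure with $Q_j\cup O$ contracted to a single vertex. Let $D_j$ be the event that no open path joins $Q_j$ to $O$. Fix the spins of $O$ to $+1$. By the Edwards--Sokal coupling, $\phi_j(D_j)$ is the ratio of the partition functions with $Q_j$ minus and with $Q_j$ plus. In particular
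\[
\phi_n(D_n)=\frac{1-\rho(2L,2K_0L)}{1+\rho(2L,2K_0L)}\ge\frac12 .
\]
Moreover, $\phi_j(\cdot\mid D_j)$ is the law of the open edges when $Q_j$ is minus and $O$ is plus. Under these boundary conditions, let $p_j$ be the probability that a plus path joins $Q_{j+1}$ to $O$. The event $D_{j+1}$ is decreasing and is contained in $D_j$, so
\[
\phi_{j+1}(D_{j+1})\le\phi_j(D_{j+1})=(1-p_j)\,\phi_j(D_j).
\]
Thus $\prod_{j<n}(1-p_j)\ge1/2$, and $p_j\le1/n$ for some $j<n$.

Translate this system by $(L+jr)e_1$. The cube $Q_j$ then lies in the minus half-space, and $Q_{j+1}$ contains all the boxes $\Lambda_r(x)$. A path realizing any $E_x$ ends in the translate of $O$. By FKG, the translated measure dominates $\PP^-$. This proves \eqref{contact}.

Suppose now that $b\le2$, and put $\varepsilon=1/8$. Then
\[
cK^{-b-\varepsilon}\le w(K)\le CK^{-b+\varepsilon}\qquad(K\ge1).
\]
Given $n$, choose $r$ so that $\PP^-(E_x)\ge w(K_1n)/2$. Then $\E^-X\ge cn^{2-b-\varepsilon}$.

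Let $|x-y|=kr$ with $1\le k\le2n$. On $E_x\cap E_y$, plus paths cross three annuli. Two have radii $r$ and $\lfloor k/(2K_0)\rfloor r$ and are centered at $x$ and at $y$. The third has radii $2K_0kr$ and $K_1L$ and is centered at $x$. Empty annuli are omitted. Two applications of Lemma~\ref{mix} give
\[
\PP^-(E_x\cap E_y)\le4\,w\Big(\Big\lfloor\frac{k}{2K_0}\Big\rfloor\Big)^2\,w\Big(\Big\lfloor\frac{K_1n}{2K_0k}\Big\rfloor\Big)\le C(nk)^{-b+\varepsilon}.
\]
Since $b\le2$, summation yields
\[
\E^-X^2\le Cn^{2-b+\varepsilon}\Big(1+\sum_{k\le2n}k^{1-b+\varepsilon}\Big)\le Cn^{4-2b+2\varepsilon}.
\]
By Cauchy--Schwarz, $\PP^-(X>0)\ge cn^{-4\varepsilon}=cn^{-1/2}$. This contradicts \eqref{contact} for large $n$.
\end{proof}

\section{Half-space critical exponents $x_1$ and $x_2$}\label{two}

An arm in a half-space has exponent at most $2$, while a plus arm near a minus wall has exponent greater than $2$. We will deduce that, at a positive fraction of scales, a typical plus arm is sensitive to a minus wall placed in the other half-space. Reflection positivity turns each such scale into a constant gain for the pair of arms.

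\subsection{One arm}

We prove the first bound in \eqref{main}. Let $Y$ and $Y'$ be the total spins of $\Lambda_R$ and $\Lambda_R(4Re_1)$. Let $E$ be the event that an open path joins these cubes. Droplets have independent signs, so $\av{YY'}=\E[YY'\mathbf 1_E]$. H\"older's inequality and the Lebowitz bound $\av{Y^4}\le3\av{Y^2}^2$ give
\[
|\Lambda_R|^2g(18R)\le\av{YY'}\le\sqrt3\,\av{Y^2}\,\PP(E)^{1/2}\le\sqrt3\,|\Lambda_R|\,\chi_{2R}\,\PP(E)^{1/2}.
\]
By \eqref{reg}, $\PP(E)\ge c$. On $E$, an open path inside $\Lambda_{2R}$ joins $\Lambda_R$ to $\partial\Lambda_{2R}$. By symmetry, with probability at least $c/6$ there is such a path ending on the face $x\cdot e_1=2R$.

Cover this face by at most $C(R/r)^2$ cubes $\Lambda_r(y)$ with $y\cdot e_1=2R+r$. Followed backwards from one of these cubes, the path realizes the translate of $A(r,R)$ by $y$. A union bound gives $P_1(r,R)\ge c(r/R)^2$.

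Let $A^+$ be the event that $A(r,R)$ is realized by a plus path. By spin reversal,
\begin{equation}\label{plus}
\PP(A^+)\ge\tfrac12P_1(r,R)\ge c\,(r/R)^2 .
\end{equation}

\subsection{Walls at many scales}

The constants are chosen in the following order. By Lemma~\ref{repel}, fix $\gamma\in(0,1)$ with $(1-\gamma)b>2$. Fix $\delta>0$ with
\begin{equation}\label{delta}
e^{-\delta}-e^{3\delta}(1-\gamma/2)\ge\gamma/4 .
\end{equation}
Let $K_2\ge K(\delta)$ be a multiple of $K_0$. Finally, take an integer $K$ so large that
\begin{equation}\label{choice}
2T^2q^{1-\gamma}\le\tfrac12,\qquad\text{where}\quad T=K_0K_2^2K,\quad q=8\,w\big(\lfloor(K-1)/2\rfloor\big).
\end{equation}

Let $N=\lfloor\log(R/r)/\log T\rfloor$, $r_k=rT^k$ and $s_k=K_2r_k$. For $0\le k<N$, define an annulus and a piece of wall inside it:
\[
U_k=\{r_k<|x|<r_{k+1}\},\qquad W_k=\{x\cdot e_1\ge s_k,\ |x|<K_0Ks_k\}.
\]
Let $V_k$ be the event that all spins of $W_k$ are $-1$. Let $E_k$ be the event that a plus path joins $\partial\Lambda_{s_k}$ to $\partial\Lambda_{Ks_k}$. It lives on $\{s_k\le|x|\le Ks_k\}$, and $A^+\subset E_k$.

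In the rest of the proof, $\PP$ denotes the measure with plus spins outside a large cube $\Lambda_M$. For large $M$, the bound $\PP(A^+)\ge c(r/R)^2$ still holds. No constant will depend on $M$, and we let $M\to\infty$ at the end.

Let $\mathcal F$ be generated by the spins outside $\bigcup_kU_k$. Apply Lemma~\ref{mix} once on the inner side of $U_k$ and once on its outer side. This gives
\begin{equation}\label{V}
\PP(V_k\mid\mathcal F)\le e^{2\delta}\,\PP(V_k).
\end{equation}
In the same way, $\PP(E_k\mid V_k,\mathcal F)\le4\,\PP(E_k\mid V_k)$.

By Lemma~\ref{mix} again, prescribing the spins on $\partial\Lambda_{K_0Ks_k}$ lowers $\PP(E_k\mid V_k)$ by at most a factor $2$. Inside that sphere, the translate of $\PP^-$ by $s_ke_1$ is an average of the measures so obtained. On $E_k$, a plus path goes from $\Lambda_{2s_k}(s_ke_1)$ to distance at least $(K-1)s_k$ from $s_ke_1$. Therefore
\begin{equation}\label{q}
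\PP(E_k\mid V_k,\mathcal F)\le q .
\end{equation}

Put $\ell_k=\mathbf 1_{V_k}/\PP(V_k)$, a variable of mean one.

\begin{lemma}\label{signal}
There is a constant $N_0$ such that, for $N\ge N_0$,
\[
\sum_{k<N}\E[\ell_k\mid A^+]\le e^{2\delta}(1-\gamma/2)N .
\]
\end{lemma}

\begin{proof}
Given $\mathcal F$, the spins in different annuli are independent. By FKG, we can couple the spins in $U_k$ with a smaller configuration whose law is $\PP(\cdot\mid V_k,\mathcal F)$. Do this independently for each $k$, and independently of $\zeta$. Let $\sigma^k\le\sigma$ equal the smaller configuration in $U_k$ and equal $\sigma$ elsewhere. The law of $(\sigma^k,\zeta)$ has density $\mathbf 1_{V_k}/\PP(V_k\mid\mathcal F)$ with respect to $\PP$.

Let $B_k$ be the event that $(\sigma^k,\zeta)\in E_k$. If $(\sigma^k,\zeta)\in A^+$, then $B_k$ occurs, and $(\sigma,\zeta)\in A^+$ by monotonicity. With \eqref{V}, this gives
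\begin{equation}\label{couple}
\E[\ell_k\mid A^+]\le e^{2\delta}\,\PP(B_k\mid A^+).
\end{equation}

Given $\mathcal F$, the events $B_k$ are independent, and by \eqref{q} each has probability at most $q$. Also $\PP(A^+)\ge cT^{-2(N+1)}$. A union bound and \eqref{choice} give
\[
\PP\Big(\sum_k\mathbf 1_{B_k}\ge(1-\gamma)N\ \Big|\ A^+\Big)\le\frac{2^Nq^{(1-\gamma)N}}{cT^{-2(N+1)}}\le CT^2\,2^{-N}.
\]
For $N\ge N_0$ this is at most $1/2$. Then $\sum_k\PP(B_k\mid A^+)\le(1-\gamma/2)N$, and \eqref{couple} completes the proof.
\end{proof}

\subsection{Two arms}

Let $\eta$ denote the spins on the plane $x\cdot e_1=0$. Given $\eta$, the two sides of the plane are independent and have mirror-image laws. This is reflection positivity \cite{FILS}. With $h(\eta)=\PP(A^+\mid\eta)/\PP(A^+)$, it gives
\begin{equation}\label{rp}
\PP(A\cap A')\ge\E\big[\PP(A^+\mid\eta)^2\big]=\PP(A^+)^2\,\E h^2 .
\end{equation}
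It remains to show that $\E h^2$ grows exponentially in $N$.

Let $\mathcal G_k$ be generated by the spins of $\eta$ with $|x|<r_{k+1}$, and put $Y_k=\E[\ell_k\mid\mathcal G_k]$. We need three properties of these variables.

First, $0\le Y_k\le H$ for a constant $H$. To see this, cover $W_k$ by a bounded number of cubes of radius $s_k/K_0$ centered in $W_k$. Write the probability of $V_k$ as a product, setting the spins of $W_k$ to $-1$ one cube at a time. The plane is at distance at least $s_k$ from each center. By Lemma~\ref{mix}, with the earlier spins pinned, conditioning on $\mathcal G_k$ at most doubles each factor.

Second, $\mathcal G_{k-1}$ involves only spins in $\Lambda_{r_k}$. Lemma~\ref{mix} therefore gives
\begin{equation}\label{drift}
\E[Y_k\mid\mathcal G_{k-1}]=\E[\ell_k\mid\mathcal G_{k-1}]\ge e^{-\delta}.
\end{equation}

Third, pin the spins of $\mathcal G_k$ and apply Lemma~\ref{mix} to $W_k$ and $\{|x|\ge r_{k+1}\}$. This gives $Y_k\le e^\delta\,\E[\ell_k\mid\eta]$. Given $\eta$, the event $A^+$ is independent of $\ell_k$. So for $N\ge N_0$, Lemma~\ref{signal} gives
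\begin{equation}\label{shift}
\sum_{k<N}\E[Y_k\mid A^+]\le e^{3\delta}(1-\gamma/2)N .
\end{equation}

We now test $h$ against $\Phi=\exp(-\lambda\sum_kY_k)$, where $\lambda=\gamma/(8H^2)$. Jensen's inequality and \eqref{shift} give
\[
\E[h\Phi]=\E[\Phi\mid A^+]\ge\exp\big(-\lambda e^{3\delta}(1-\gamma/2)N\big).
\]
For $t\ge0$ we have $e^{-t}\le1-t+t^2/2$. Conditioning successively on the $\mathcal G_k$ and using \eqref{drift}, we obtain
\[
\E\Phi^2\le\exp\big((-2\lambda e^{-\delta}+2\lambda^2H^2)N\big).
\]
By Cauchy--Schwarz and \eqref{delta},
\[
\E h^2\ge\frac{\E[h\Phi]^2}{\E\Phi^2}\ge\exp\Big(\Big(\frac{\lambda\gamma}2-2\lambda^2H^2\Big)N\Big)=\exp\Big(\frac{\gamma^2N}{32H^2}\Big).
\]
For $N<N_0$ we use $\E h^2\ge1$. In both cases
\[
\E h^2\ge c\,(R/r)^\kappa,\qquad\kappa=\frac{\gamma^2}{32H^2\log T}.
\]
Insert this in \eqref{rp}, let $M\to\infty$, and use \eqref{plus}. This proves the second bound in \eqref{main}, and with it the theorem. \qed

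\section{Conclusions}\label{concl}

Table 1 summarizes the comparison. Critical Ising droplets and percolation clusters on $\Z^3$ have different critical exponents and different macroscopic crossing probabilities. For the lattice gas, the question raised in \cite{BLDC} therefore has a negative answer, however close the fitted values of $\tau$ may be.

\begin{center}
\textbf{TABLE 1}\\[4pt]
\begin{tabular}{ll}
\hline
\textbf{Model on $\Z^3$} & \textbf{Half-space exponents}\\
\hline
Bond or site percolation & $x_2=2x_1$\\
Symmetric percolation with range of dependence $<2r$ & $x_2=2x_1$\\
Critical Ising droplets & $x_2\le2x_1-\kappa$\\
\hline
\end{tabular}
\end{center}

The proof gives no useful numerical value of $\kappa$, and it does not show that $\tau$ itself differs between the two models. It covers spins $\pm1$, for which \eqref{bubble}--\eqref{dens} are available. For the spin-1 magnet and the nuclear collisions of \cite{BLDC}, the consequence is that each can belong to at most one of the two classes.

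\end{document}
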